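\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\X}{{\mathcal{X}}}
\newcommand{\Y}{{\mathcal{Y}}}
\newcommand{\Se}{{\mathcal{S}_e}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Iterated sumsets and Hilbert cubes\\ in the squares and in higher powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper has a global and a local part.

1) If $\A_1+\cdots+\A_k$ lies in the squares up to $N$, then the smallest summand has $O((\log N)^{2/(k+2)+\eps})$ elements. For $k=2$ this lowers the exponent from $1$ to $1/2$ in Gyarmati's theorem and in the Erd\H os--Moser problem. For $k=3$ it lowers it from $4/5$ to $2/5$. For higher powers the exponent is $1/k$. All this follows from one inequality, uniform in $k$, which also shows that a Hilbert cube of dimension $d$ in the squares has $2^d\le(\log N)^{1+o(1)}$.

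2) The local input concerns sumsets $\A+\B$ in a proper subgroup $G$ of $\F_p^*$. We give a self-contained proof that $|\A||\B|^2\ll|G|^{1+\eps}$ when $|\A|\ge|G|^\eps$.
\end{abstract}

\section{Introduction}
\subsection{Aims}
Dietmann, Elsholtz and Ruzsa \cite{DER} and Croot, Mao and Yip \cite{CMY} recently studied sumsets and Hilbert cubes
\[
\mathcal H(a_0;a_1,\ldots,a_d)=a_0+\{0,a_1\}+\cdots+\{0,a_d\}
\]
in multiplicatively defined sets. A common approach is to show that the summands occupy few residue classes modulo primes, and then to apply Gallagher's larger sieve. About $\sqrt p$ classes modulo $p$ lead to a bound of about $\log N$. This is how the bound for squareful numbers arises in \cite{DER}, and the same mechanism governs the basic example of the subject, the set of squares.

Our aim is to go below this threshold by a power for the squares and for higher powers. We treat any number of summands, so that binary sumsets and Hilbert cubes become the two extreme cases of one theorem.

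\subsection{Notation}
For an integer $e\ge2$ let $\Se=\{1,2^e,3^e,\ldots\}$. All summands are finite and non-empty, $N\ge3$, and $L=\log N$. Arithmetic progressions have non-zero difference. We write $\F$ for an algebraic closure of $\F_p$. The symbols $\partial^jF$ and $F^{(j)}$ denote the ordinary $j$-th derivative with respect to the variable $y$.

\subsection{Known and new tools from additive combinatorics}
The benchmark for sumsets in multiplicative subgroups was obtained by Stepanov's method.

\begin{lemma}[Hanson and Petridis \cite{HP}]\label{lem:HP}
If $G$ is a proper subgroup of $\F_p^*$ and $\A+\B\subset G\cup\{0\}$, then $|\A||\B|\le|G|+|\B\cap(-\A)|$.
\end{lemma}

For the quadratic residues this gives $\min(|\A|,|\B|)\ll\sqrt p$. The square-root barrier was broken very recently in \cite{Paley}, by a reverse form of Stepanov's method. We use neither result, but prove the following estimate from first principles. Its unbalanced shape is essential for iterated sumsets.

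\begin{theorem}\label{thm:local}
Let $r\ge2$ be an integer and let $G$ be a proper subgroup of $\F_p^*$ of order $h$. Suppose that $\A,\B\subset\F_p$ satisfy $\A+\B\subset G\cup\{0\}$ and $|\A|\ge4rh^{1/r}$. Then
\[
|\A||\B|^2\ll_r h^{1+1/r}.
\]
\end{theorem}

Sumsets without long progressions must grow. This principle was used by Croot, Ruzsa and Schoen \cite{CRS}, by Dietmann and Elsholtz \cite{DE}, and by Elsholtz, Ruzsa and Wurzinger \cite{ERW}. We need a version in which two sumsets grow side by side. Part (a) is well known.

\begin{lemma}\label{lem:growth}
Let $\X,\Y,\C\subset\Z$.
\begin{enumerate}
\item[(a)] If $\X+\C$ contains no three-term progression, then $|\X+\C|=|\X||\C|$.
\item[(b)] If $\X+\Y+\C$ contains no four-term progression, then
\[
|\X+\C|\,|\Y+\C|\ge|\X||\Y||\C|.
\]
If moreover $|\C|=2$, then $|\X+\C|=2|\X|$ or $|\Y+\C|=2|\Y|$.
\end{enumerate}
\end{lemma}

\subsection{Main results: sumsets and Hilbert cubes in the squares and in higher powers}
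We begin with earlier work. Erd\H os and Moser asked how many integers can have all their pairwise sums square. Rivat, S\'ark\"ozy and Stewart \cite{RSS} obtained the bound $O(\log N)$ for subsets of $[1,N]$. Gyarmati \cite{Gy} proved that $\A+\B\subset\Se\cap[1,N]$ implies
\[
\min(|\A|,|\B|)\ll_e\log N.
\]
Elsholtz and Wurzinger \cite{EW} showed that $|\B|\ll_e\log N(\log\log N)^2$ once $|\A|$ exceeds a suitable multiple of $\log\log N$. For three summands, Elsholtz, Ruzsa and Wurzinger \cite{ERW} bounded the smallest one by $O((\log N)^{4/5})$ for $e=2$ and by $O_e((\log N)^{1/2})$ for $e\ge3$. Hilbert cubes in the squares have dimension $O(\log\log N)$ by \cite{DE}.

Here is our main result. Put $\theta=1/2$ if $e=2$, and $\theta=1$ if $e\ge3$.

\begin{theorem}[Iterated sumsets in powers]\label{thm:main}
Let $e\ge2$, $k\ge2$ and $\eps>0$. Let $\A_1,\ldots,\A_k\subset\Z$ satisfy $|\A_1|\ge\cdots\ge|\A_k|$ and
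\[
\A_1+\cdots+\A_k\subset\Se\cap[1,N].
\]
If $|\A_2|\cdots|\A_k|\ge(\log N)^\eps$, then
\[
|\A_1||\A_2|\bigl(|\A_3|\cdots|\A_k|\bigr)^{\theta}\ll_{e,\eps}(\log N)^{1+\eps}.
\]
The implied constant does not depend on $k$.
\end{theorem}

For $k=2$ this bounds the product of the two sizes by essentially the quantity previously known to bound each of them. Some hypothesis on the smaller summands is needed, as one sees by taking them to be singletons.

\begin{corollary}[The smallest summand]\label{cor:min}
If $k\ge2$ and $\A_1+\cdots+\A_k\subset\Se\cap[1,N]$, then
\[
\min_i|\A_i|\ll_{e,\eps}
\begin{cases}
(\log N)^{2/(k+2)+\eps}&\text{if }e=2,\\
(\log N)^{1/k+\eps}&\text{if }e\ge3.
\end{cases}
\]
\end{corollary}

Thus, up to $\eps$, Gyarmati's exponent $1$ becomes $1/2$, and the exponents $4/5$ and $1/2$ of \cite{ERW} become $2/5$ and $1/3$.

\begin{corollary}[The Erd\H os--Moser problem]\label{cor:EM}
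If $\A\subset[1,N]$ and the sum of any two distinct elements of $\A$ is a square, then $|\A|\ll_\eps(\log N)^{1/2+\eps}$.
\end{corollary}

Theorem \ref{thm:main} contains the bound $O(\log\log N)$ for Hilbert cubes. For summands of size two its proof gives more.

\begin{corollary}[Hilbert cubes]\label{cor:cubes}
Fix $e\ge2$. If $a_1,\ldots,a_d$ are positive integers and $\mathcal H(a_0;a_1,\ldots,a_d)\subset\Se\cap[1,N]$, then
\[
d\le\Bigl(\frac1{\log2}+o(1)\Bigr)\log\log N.
\]
\end{corollary}

\begin{remark}
The case of interest in Corollary \ref{cor:cubes} is $e=2$, since for $e\ge3$ it also follows from \cite{EW} and Lemma \ref{lem:growth}(a). It does not improve the order of magnitude $\log\log N$. The quantities in all three corollaries are expected to be bounded, and we do not prove this.
\end{remark}

\subsection{Gallagher's larger sieve and a single good prime}
That progress on Paley-type problems can be fed into the larger sieve was pointed out by G\"ulo\u{g}lu and Murty \cite{GM}, in the setting of Diophantine tuples. We use Gallagher's argument \cite{Ga} in the following form.

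\begin{lemma}\label{lem:sieve}
Let $\A,\B\subset\Z$ each have diameter at most $N$, and let $|\A|\le|\B|$. There is a prime $p\equiv1\pmod e$ with $p\ll_e|\B|\log N$ such that
\[
|\A\bmod p|\ge|\A|/2\qquad\text{and}\qquad|\B\bmod p|\ge|\B|/2.
\]
\end{lemma}

Finding the prime thus costs one factor $|\B|$, and Theorem \ref{thm:local} supplies exactly one such factor more than Lemma \ref{lem:HP}.

\section{Proofs}
\subsection{Proof of Theorem \ref{thm:local}}
We first describe the idea. A polynomial of degree about $h$ is determined by about $\mu=h/|\B|$ derivatives at the points of $\B$. For the polynomials we use, the hypothesis makes these derivatives polynomials of degree about $\mu$ in $b\in\B$. So a space of dimension about $h$ lies in one of dimension about $\mu^2$. This gives $|\B|\ll\sqrt h$, as in Stepanov's method. We multiply both spaces by all polynomials of degree less than $\delta$ in parameters ranging over $\A$. After normalisation the dimensions become $h/\delta$ and $(\mu/\delta)^2$. The gain is $\delta$, which can be almost as large as $|\A|$.

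\medskip
\noindent{\bf Assumptions.} Let $h,E,r,K,\delta$ be positive integers with
\begin{equation}\label{eq:assume}
2h<p,\qquad h\le E\le\frac{3h}2,\qquad K\ge4r+2,\qquad(2K)^r\delta\le\frac h2.
\end{equation}
Let $\C_1,\ldots,\C_r\subset\F$ be pairwise disjoint sets of size $K\delta$. For $0\le i\le r$ put
\[
\Omega_i=\C_1\times\cdots\times\C_i,\qquad f_i=(y+t_1)\cdots(y+t_i),\qquad\Psi_i=f_i^E.
\]
Here $\Omega_0$ is a single point and $f_0=1$. We omit the index when $i=r$. Letting $(t_1,\ldots,t_i)$ run through $\Omega_i$, we regard a polynomial in $t_1,\ldots,t_i,y$ as an element of $\F[y]^{\Omega_i}$. Its value at $y=c$ is then a vector in $\F^{\Omega_i}$.

Let $V_D$ be the space of polynomials in $t_1,\ldots,t_r$ of degree less than $D$ in each variable, and define
\[
U=\operatorname{span}\{v\Psi(c):v\in V_\delta,\ c\in\F\}\subset\F^\Omega.
\]
The values of a vector polynomial span the same space as its coefficients. Hence $U$ also contains all the vectors $v\Psi^{(j)}(c)$ with $v\in V_\delta$.

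\begin{proposition}\label{prop:lower}
Under these assumptions, $\dim U\ge\bigl(K\delta/(8r+32)\bigr)^r$.
\end{proposition}

\begin{proposition}\label{prop:upper}
Suppose in addition that $E=h+\mu$, and that $\B\subset\F$ satisfies $\mu|\B|>rE$ and $(a+b)^h=1$ for all $a\in\C_1\cup\cdots\cup\C_r$ and $b\in\B$. Then
\[
\dim U\ll_r(1+\mu/\delta)^2\delta^r.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Since $|\A|,|\B|\le h+1$, we may assume that $h$ and $|\B|$ are large in terms of $r$. Split $\A\cap(-\B)$ into two parts as evenly as possible. Remove the first part from $\A$ and the negative of the second from $\B$. Each set retains at least a third of its elements. So we may assume that
\[
\A+\B\subset G,\qquad rh^{1/r}\le|\A|\le h,\qquad 8r\le|\B|\le h.
\]
Put
\[
\delta=\Bigl\lfloor\frac{|\A|}{rh^{1/r}}\Bigr\rfloor,\qquad
K=\Bigl\lfloor\frac12\Bigl(\frac h{2\delta}\Bigr)^{1/r}\Bigr\rfloor,\qquad
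\mu=\Bigl\lceil\frac{2rh}{|\B|}\Bigr\rceil,\qquad E=h+\mu.
\]
Then $h/\delta\ge h^{1/r}$, so $K$ is large and $K^r\gg_rh/\delta$. Also $\mu\le h/2$ and $\mu|\B|\ge2rh>rE$. As $G$ is proper, $2h<p$, and \eqref{eq:assume} holds. Since $K\le h^{1/r}$ we have $rK\delta\le|\A|$, and we can choose the sets $\C_i$ inside $\A$.

The two propositions give
\[
h/\delta\ll_rK^r\ll_r(1+\mu/\delta)^2.
\]
The left side is large, so $\mu\ge\delta$. Therefore $h\delta\ll_r\mu^2\ll_rh^2/|\B|^2$. This says that $\delta|\B|^2\ll_rh$, and the theorem follows from $|\A|\ll_r\delta h^{1/r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We use the following interpolation principle twice. If $Q\in\F[y]^\Omega$ has degree less than $ms$, where $s\le p$, and $c_1,\ldots,c_m\in\F$ are distinct, then all values of $Q$ lie in the span of the $Q^{(j)}(c_l)$ with $j<s$ and $l\le m$. Indeed, a linear functional killing these vectors sends $Q$ to a polynomial with $m$ zeros of order at least $s$, hence to zero.

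For $j<\mu$ put $P_j=f^{-h}\Psi^{(j)}$. As $f^{E-j}$ divides $\Psi^{(j)}$, this is a polynomial of degree at most $r\mu$ in $y$. For $b\in\B$ we have $f(b)^h=1$ on $\Omega$, so $P_j(b)=\Psi^{(j)}(b)$. Apply the principle to $\Psi$ at the points of $\B$. It shows that all values of $\Psi$ lie in the span of the values of $P_0,\ldots,P_{\mu-1}$.

Next let $m=\lceil(r\mu+1)/\delta\rceil$, and choose distinct $c_1,\ldots,c_m\in\F$ outside $-(\C_1\cup\cdots\cup\C_r)$. By the principle again, the values of $P_j$ lie in the span of the $P_j^{(u)}(c_l)$ with $u<\delta$. Leibniz's rule gives
\[
P_j^{(u)}=\sum_{w=0}^u\binom uw(f^{-h})^{(w)}\Psi^{(j+u-w)}.
\]
For $w<\delta$, the function $f^{h+\delta}(f^{-h})^{(w)}$ is a polynomial of degree at most $\delta$ in each $t_i$. It follows that
\begin{equation}\label{eq:contain}
U\subset\sum_{l=1}^mf(c_l)^{-h-\delta}\sum_{j<\mu+\delta}V_{2\delta}\Psi^{(j)}(c_l).
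\end{equation}

To bound the inner sum, differentiate the identity $f\Psi'=Ef'\Psi$ exactly $j-1$ times. This expresses $f\Psi^{(j)}$ in terms of lower derivatives of $\Psi$, with coefficients of degree at most one in each $t_i$. Hence, for $j\ge1$,
\[
f(c_l)V_{2\delta-1}\Psi^{(j)}(c_l)\subset\sum_{j'<j}V_{2\delta}\Psi^{(j')}(c_l).
\]
The subspace $f(c_l)V_{2\delta-1}$ has codimension $(2\delta)^r-(2\delta-1)^r\le r(2\delta)^{r-1}$ in $V_{2\delta}$. So each $j\ge1$ adds at most $r(2\delta)^{r-1}$ to the dimension of the inner sum in \eqref{eq:contain}, and
\[
\dim U\le m\bigl((2\delta)^r+(\mu+\delta)r(2\delta)^{r-1}\bigr)\ll_r(1+\mu/\delta)^2\delta^r.\qedhere
\]
\end{proof}

Proposition \ref{prop:lower} is proved one variable at a time, by means of three lemmas. Let $M_i(J)$ be the matrix over $\F[y]$ whose columns are indexed by $\Omega_i$ and whose rows are the vectors $v\Psi_i^{(j)}$. Here $0\le j<J$, and $v$ runs through the monomials in $t_1,\ldots,t_i$ of degree less than $\delta$ in each variable. Let $\rho_i(J)$ be its rank over $\F(y)$, and let $R_i(J,c)\subset\F^{\Omega_i}$ be its row space at $y=c$. For $J\le E$,
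\begin{equation}\label{eq:column}
\begin{gathered}
\text{each entry in column $t$ is $f_i(t,y)^{E-J}$ times}\\
\text{a polynomial in $y$ of degree at most $iJ$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:special}
Let $J\le E$ and $2J\le p$. For all but at most $2i$ points $c\in\F$ outside $-(\C_1\cup\cdots\cup\C_i)$ we have $\dim R_i(2J,c)\ge\rho_i(J)/2$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_i(J)$ and choose a non-zero $\rho\times\rho$ minor $W(y)$ of $M_i(J)$. By \eqref{eq:column}, it has at most $\rho iJ$ zeros outside $-(\C_1\cup\cdots\cup\C_i)$, counted with multiplicity.

Suppose that $\dim R_i(2J,c)<\rho/2$. Then the $\rho$ chosen columns, taken in $M_i(2J)$ and evaluated at $c$, satisfy more than $\rho/2$ independent linear relations. For each such relation $\lambda$ and each $v$, the polynomial $\sum_t\lambda_tv(t)\Psi_i(t,y)$ vanishes to order at least $2J$ at $c$. Its derivatives of order less than $J$ therefore vanish to order at least $J$. Column operations with constant coefficients show that $W$ vanishes at $c$ to order more than $\rho J/2$. There are at most $2i$ such points $c$.
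\end{proof}

The next lemma is a Wronskian argument of the kind familiar from Dyson's lemma \cite{Dy}. It uses in an essential way that the degrees are smaller than the characteristic.

\begin{lemma}\label{lem:interpolate}
Let $\C\subset\F$ have $K\delta$ elements, let $S\ge1$ be an integer, and suppose that $Y=K(S+\delta)<p$. There is a set $\C'\subset\C$ with $|\C'|>(K-1)\delta$ and the following property. Given any polynomials $q_a(y)$ for $a\in\C'$, there is $\phi\in\F[t,y]$ with $\deg_t\phi<\delta$ and $\deg_y\phi\le Y$ such that
\[
\phi(a,y)\equiv q_a(y)\pmod{(y+a)^S}\qquad(a\in\C').
\]
\end{lemma}

\begin{proof}
Since $\delta(Y+1)>K\delta(S+\delta)$, there is a non-zero $P(t,y)$ within these degree bounds such that $(y+a)^{S+\delta}$ divides $P(a,y)$ for all $a\in\C$. Write
\[
P=\sum_{l=1}^s\tau_l(t)\pi_l(y),
\]
where $s\le\delta$, the $\tau_l$ are linearly independent of degree less than $\delta$, and the $\pi_l$ are monic of distinct degrees $n_l\le Y$. The Wronskian of the $\pi_l$ has leading coefficient $\prod_{l<l'}(n_{l'}-n_l)$, which is non-zero as $Y<p$. Thus $P,\partial P,\ldots,\partial^{s-1}P$ form a basis of a submodule $\Lambda_0$ of full rank in $\Lambda=\bigoplus_l\tau_l\F[y]$. Every $Q\in\Lambda_0$ satisfies $(y+a)^S\mid Q(a,y)$ for all $a\in\C$.

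Among the bases of $\Lambda_0$ with all $y$-degrees at most $Y$, take one with the least sum of degrees. Its leading coefficients are linearly independent, since a dependence would allow one degree to be lowered. They therefore span $\sum_l\F\tau_l$. By cancelling leading terms, every element of $\Lambda$ can be reduced modulo $\Lambda_0$ to one of $y$-degree at most $Y$.

Let $\C'=\{a\in\C:\tau_1(a)\ne0\}$. By the Chinese remainder theorem, the required congruences have a solution in $\tau_1\F[y]$. Reducing it modulo $\Lambda_0$ gives $\phi$.
\end{proof}

\begin{lemma}\label{lem:step}
If $0\le i<r$, $J\ge\delta$ and $2KJ\le h/2$, then
\[
\rho_{i+1}(2KJ)\ge\frac{K\delta}{8r+32}\,\rho_i(J).
\]
\end{lemma}

\begin{proof}
Put $\rho=\rho_i(J)$ and $T=2J$. Apply Lemma \ref{lem:interpolate} to $\C_{i+1}$ with $S=2T$. This is allowed because $Y=K(2T+\delta)\le3KT<p$. Let $\C^*$ consist of those $a\in\C'$ with $\dim R_i(T,-a)\ge\rho/2$. The sets $\C_j$ are disjoint, so Lemma \ref{lem:special} gives
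\[
|\C^*|\ge(K-1)\delta-2r\ge K\delta/2.
\]
Let $Z(J')\subset\F[y]^{\Omega_{i+1}}$ be the $\F$-space of combinations of the rows of $M_{i+1}(J')$ with coefficients in $\F[y]$ of degree at most $Y$. We estimate $\dim Z(KT)$ from both sides.

We claim that for $a\in\C^*$ and $g\in R_i(T,-a)$ there is $F_{a,g}\in Z(T)$ such that, for all $a'\in\C^*$,
\begin{equation}\label{eq:leading}
F_{a,g}\big|_{t_{i+1}=a'}\equiv\mathbf 1_{a'=a}\,g\,(y+a')^{E+T}\pmod{(y+a')^{E+T+1}}.
\end{equation}
By linearity we may take $g=v\Psi_i^{(l)}(-a)$ with $l<T$. By Leibniz's rule there are polynomials $q_0(y),\ldots,q_l(y)$ such that
\[
(y+a)^{E+T}\partial^l\bigl((y+a)^{-E}Q\bigr)=\sum_{u=0}^lq_uQ^{(u)}
\]
for every $Q$. In fact $q_u$ is a constant multiple of $(y+a)^{T-l+u}$. By Lemma \ref{lem:interpolate}, choose $\phi_u$ with
\[
\phi_u(a',y)\equiv\mathbf 1_{a'=a}\,q_u(y)\pmod{(y+a')^{2T}}\qquad(a'\in\C^*),
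\]
and set
\[
F_{a,g}=v\sum_{u=0}^l\phi_u(t_{i+1},y)\Psi_{i+1}^{(u)}.
\]
At $t_{i+1}=a'$ we have $\Psi_{i+1}=(y+a')^E\Psi_i$, so $(y+a')^{2T}\Psi_{i+1}^{(u)}$ is divisible by $(y+a')^{E+T+1}$ when $u<T$. Modulo this power, $F_{a,g}$ is therefore zero if $a'\ne a$, and equals $v(y+a)^{E+T}\Psi_i^{(l)}$ if $a'=a$. This proves \eqref{eq:leading}.

Now let $a$ run through $\C^*$, let $g$ run through a basis of $R_i(T,-a)$, and let $0\le j<(K-1)T$. The vectors $\partial^jF_{a,g}$ lie in $Z(KT)$, and we show that they are linearly independent. In a non-trivial relation, take the largest $j$ that occurs and an $a$ that occurs with it. Restrict to $t_{i+1}=a$ and consider the coefficient of $(y+a)^{E+T-j}$. By \eqref{eq:leading}, this coefficient is a non-trivial combination of the basis vectors $g$, multiplied by
\[
(E+T)(E+T-1)\cdots(E+T-j+1).
\]
All these factors lie between $1$ and $2h<p$, so the coefficient is non-zero, a contradiction. Hence
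\begin{equation}\label{eq:Zlower}
\dim Z(KT)\ge(K-1)T\cdot\frac{K\delta}2\cdot\frac\rho2\ge\frac{KT\cdot K\delta\rho}8.
\end{equation}

For the upper bound, choose $\rho_{i+1}(KT)$ columns spanning the column space of $M_{i+1}(KT)$ over $\F(y)$. An element of $Z(KT)$ is determined by its entries in these columns. By \eqref{eq:column}, each entry is a fixed polynomial times one of degree at most $Y+rKT$. Thus
\[
\dim Z(KT)\le\rho_{i+1}(KT)(Y+rKT+1)\le(r+4)KT\rho_{i+1}(KT).
\]
Comparison with \eqref{eq:Zlower} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We have $\rho_0(\delta)=1$. By \eqref{eq:assume} we may apply Lemma \ref{lem:step} with $J=(2K)^i\delta$ for $i=0,\ldots,r-1$. This gives
\[
\rho_r\bigl((2K)^r\delta\bigr)\ge\bigl(K\delta/(8r+32)\bigr)^r.
\]
Since $\F$ is infinite, this rank is attained at some point $y=c$, and the row space there is contained in $U$.
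\end{proof}

\subsection{Application of the larger sieve}

\begin{proof}[Proof of Lemma \ref{lem:sieve}]
If $|\A\bmod p|<|\A|/2$, then $p$ divides $a-a'$ for more than $|\A|/2$ pairs $a>a'$ in $\A$. The product of all these differences is at most $N^{|\A|^2/2}$. So the sum of $\log p$ over such primes is at most $|\A|\log N$, and likewise for $\B$. By the prime number theorem for progressions, the primes $p\equiv1\pmod e$ up to $C_e|\B|\log N$ have $\sum\log p>2|\B|\log N$ if $C_e$ is large enough. One of them has both required properties.
\end{proof}

We can now settle the case of two summands.

\begin{proposition}\label{prop:two}
Let $\eta>0$. If $\A+\B\subset\Se\cap[1,N]$ and $|\A|,|\B|\ge L^\eta$, then $|\A||\B|\ll_{e,\eta}L^{1+\eta}$.
\end{proposition}

\begin{proof}
We may assume that $\eta\le1/2$, that $N$ is large, and that $|\A|\le|\B|$. Suppose first that $|\B|\le L^2$, and take $p$ from Lemma \ref{lem:sieve}. The non-zero $e$-th powers modulo $p$ form a proper subgroup $G$ of order $h\ll_e|\B|L\le L^3$. The reduction of $\A+\B$ lies in $G\cup\{0\}$. With $r=\lceil4/\eta\rceil$ we have
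\[
4rh^{1/r}\le L^\eta/2\le|\A\bmod p|.
\]
Theorem \ref{thm:local} gives
\[
|\A||\B|^2\ll_\eta h^{1+1/r}\ll_{e,\eta}|\B|L^{1+\eta},
\]
as required.

If $|\B|>L^2$, apply this case to subsets of $\A$ and $\B$ of sizes $\lceil L^\eta\rceil$ and $\lfloor L^2\rfloor$. For large $N$ this gives a contradiction.
\end{proof}

\section{Iterated sumsets, proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
If a non-zero integer $u$ is a difference of two elements in each of $j$ sets, then the sum of these sets contains a translate of $\{0,u,\ldots,ju\}$.

In (a), the sets $\X$ and $\C$ therefore have no common non-zero difference, and all sums $x+c$ are distinct. In (b), the three sets have no common non-zero difference, so the map $(x,y,c)\mapsto(x+c,y+c)$ is injective. Finally, if $\C=\{c,c+u\}$, then $u$ fails to be a difference in one of $\X$ and $\Y$. Adding $\C$ doubles the size of that set.
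\end{proof}

There is no four-term progression of squares (Fermat and Euler). For $e\ge3$ there is no three-term progression of positive $e$-th powers (Darmon and Merel \cite{DM}).

Suppose that $\A_1+\cdots+\A_k\subset\Se$. Write $\A_I=\sum_{i\in I}\A_i$, with $\A_\emptyset=\{0\}$. Each $\A_I$ lies in a translate of $\Se$. Let $\X=\A_I$ and $\Y=\A_{I'}$ with $I,I'$ disjoint, and let $i\notin I\cup I'$. Lemma \ref{lem:growth} gives the following rule:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{adding $\A_i$ to a suitable one of $\X,\Y$ multiplies $|\X||\Y|$}\\
\text{by at least $|\A_i|^\theta$, and by $2$ if $|\A_i|=2$.}
\end{gathered}
\end{equation}
For example, start from $\X=\Y=\{0\}$ and distribute in this way the summands indexed by a set $I$. At the end $\X+\Y=\A_I$, so $|\A_I|^2\ge|\X||\Y|$ and
\begin{equation}\label{eq:quarter}
|\A_I|\ge\Bigl(\prod_{i\in I}|\A_i|\Bigr)^{1/4}.
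\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\eta=\eps/10$ and $\Pi=|\A_1||\A_2|(|\A_3|\cdots|\A_k|)^\theta$.

Suppose that $|\A_2|\ge L^\eta$. Start from $\X=\A_1$ and $\Y=\A_2$, and distribute the other summands by \eqref{eq:rule}. We end with
\[
\X+\Y\subset\Se\cap[1,N],\qquad|\X|,|\Y|\ge L^\eta,\qquad|\X||\Y|\ge\Pi.
\]
Proposition \ref{prop:two} gives $\Pi\ll_{e,\eps}L^{1+\eta}$.

Now suppose that $|\A_2|<L^\eta$. Then $|\A_3|\cdots|\A_k|\ge L^{9\eta}$, and each factor is less than $L^\eta$. So there are disjoint sets $I,I'\subset\{3,\ldots,k\}$ such that the product of the $|\A_i|$ over each of them lies in $[L^\eta,L^{2\eta}]$. Start from
\[
\X=\A_1+\A_I,\qquad\Y=\A_2+\A_{I'}.
\]
By \eqref{eq:quarter} both sets have at least $L^{\eta/4}$ elements, and clearly $|\X||\Y|\ge|\A_1||\A_2|$. After the remaining summands have been distributed by \eqref{eq:rule}, we have $|\X||\Y|\ge\Pi L^{-4\eta}$. Proposition \ref{prop:two}, with $\eta/4$ in place of $\eta$, gives $\Pi\ll_{e,\eps}L^{1+5\eta}$.

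No constant in either case depends on $k$.
\end{proof}

\section{Proofs of Corollaries \ref{cor:min}, \ref{cor:EM} and \ref{cor:cubes}}

For Corollary \ref{cor:min}, let $n=\min_i|\A_i|$. We may assume that $n\ge L^\eps$. Theorem \ref{thm:main} then gives
\[
n^{2+\theta(k-2)}\ll_{e,\eps}L^{1+\eps}.
\]
The exponent on the left is $(k+2)/2$ for $e=2$ and $k$ for $e\ge3$, which proves the claim.

For Corollary \ref{cor:EM}, split $\A$ into two parts as evenly as possible. Their sumset lies in $\mathcal S_2\cap[1,2N]$, so Corollary \ref{cor:min} applies with $k=2$.

For Corollary \ref{cor:cubes}, write the cube as a sum of $d$ sets of size two, absorbing $a_0$ into the first. Fix $\eta>0$ and put $s=\lceil\eta\log_2L\rceil$. We may assume that $d\ge2s$. Let $\X$ and $\Y$ be the sums of two disjoint groups of $s$ summands. By \eqref{eq:quarter}, each has at least $L^{\eta/4}$ elements. By \eqref{eq:rule}, each of the other $d-2s$ summands can be added so as to double $|\X||\Y|$. Proposition \ref{prop:two} now gives $2^{d-2s}\ll_{e,\eta}L^{1+\eta}$, whence
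\[
d\le(1+3\eta)\frac{\log\log N}{\log2}+O_{e,\eta}(1).
\]
Since $\eta$ is arbitrary, the corollary follows.

\end{document}
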